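\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Conjecture}{Conjecture}[section]
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newenvironment{Proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}
\begin{document}
\title{Fano threefolds with singularities\\ of bounded multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that log terminal Fano threefolds whose points have bounded multiplicity have bounded anticanonical degree and are birationally bounded. Nothing is assumed about their index, discrepancies or Picard number.
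\end{abstract}

\section{Introduction}

Nikulin proved that log terminal del Pezzo surfaces are bounded once the multiplicities of their singular points are bounded. This paper concerns the same problem in dimension three. We work over $\CC$ and begin with the terminology.

\begin{Definition}
A Fano threefold is a normal projective threefold $X$ with log terminal (klt) singularities and ample $-K_X$. We write $\mathcal F(m)$ for the class of Fano threefolds all of whose points have multiplicity at most $m$.
\end{Definition}

\begin{Definition}
A class of varieties is birationally bounded if its members are birational to projective varieties of bounded dimension and degree.
\end{Definition}

\begin{Remark}\rm
A member of $\mathcal F(m)$ need not be $\Q$-factorial, and it may have any number of singular curves and points. Locally, the multiplicity controls neither the index nor the discrepancies. For example, the cyclic quotient surface singularity with chain $[2,\dots,2,3,2,\dots,2]$, with $j$ twos on each side, has multiplicity $3$ and minimal log discrepancy $2/(j+3)$.
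\end{Remark}

\noindent{\bf Main Theorem.} {\it For every $m$ there is a constant $C(m)$ with the following property. For each $X\in\mathcal F(m)$ there is a positive integer $k$ such that $|-kK_X|$ defines a birational map and
$$(-kK_X)^3\le C(m).$$
In particular, $(-K_X)^3\le C(m)$, and $\mathcal F(m)$ is birationally bounded.}

\begin{Remark}\rm
We do not compute $C(m)$, but it must grow at least exponentially. Let $m\ge2$, let $a=F_{2m-1}$ and $b=F_{2m}$ be Fibonacci numbers, and put $u=-ae_1-be_2$. The rays $e_1,e_2,u,e_3,u-e_3$ define a toric Fano $\PP(1,a,b)$-bundle over $\PP^1$. Its transversal singularities have chains $[2,3,\dots,3,2]$ and $[2,3,\dots,3]$, each with $m-2$ threes, so it lies in $\mathcal F(m)$. With $s=a+b+1$, its degree is $s^2(s+3)/(ab)>4F_{2m+1}$.
\end{Remark}

\begin{Remark}\rm
The theorem fails for log canonical singularities. Take a fixed smooth cubic in the last three coordinates of $\PP_{\PP^1}(\OO\oplus\OO(q)^{\oplus3})$, $q\ge0$. This threefold is log canonical with multiplicities at most $3$, and its anticanonical class is ample of degree $6q+18$.
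\end{Remark}

The closest earlier results are the following.

1) Nikulin \cite{Ni} bounded the Picard number of the minimal resolution of a log terminal del Pezzo surface in terms of the maximal multiplicity. Alexeev \cite{Al} proved that $\eta$-log canonical del Pezzo surfaces are bounded for each $\eta>0$.

2) Fano threefolds of given index are bounded, by Borisov \cite{Bo1,Bo2}.

3) For $\eta$-log canonical Fano threefolds, Jiang \cite{Ji1,Ji2} bounded the degree and proved birational boundedness. Birkar \cite{Bi} proved that $\eta$-log canonical Fano varieties are bounded in every dimension.

4) Degree bounds of optimal order in $\eta$ are due to Jiang and Zou \cite{JZ} for threefolds, and to Bie, Du and Yu \cite{BDY} in general.

5) Without a restriction on the singularities, both conclusions of the Main Theorem fail. For the degree one can take $\PP(1,1,1,q)$, and birational unboundedness was proved by Lin \cite{Li}.

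The results in 2)--4) all need a positive lower bound for the log discrepancies, which our hypothesis does not supply. The full analogue of Nikulin's theorem would read as follows.

\begin{Conjecture}
Log terminal Fano varieties of given dimension, with multiplicities at most $m$, form a bounded family.
\end{Conjecture}

The Main Theorem settles the degree part and the birational part of this conjecture in dimension three. We do not prove that $\mathcal F(m)$ is a bounded family, and we prove nothing in higher dimension.

The reduction to a pencil of surfaces uses known methods, which are credited where they appear. The difficulty is that the members of the pencil may have arbitrarily bad singularities at its base points. Sections 4 and 5 show that there are no base points once the degree is large.

\section{Conventions and elementary lemmas}

Fix $m\ge2$ and $X\in\mathcal F(m)$, and put $L=-K_X$. We use Kawamata--Viehweg vanishing and inversion of adjunction as in \cite{KM}. We also use the following consequence of Nadel vanishing, called the \emph{connectedness principle}: if $\Theta\sim_\Q\theta L$ is effective and $\theta<1$, then the non-klt locus of $(X,\Theta)$ is connected. Recall that $X$ is rationally connected \cite{Zh}.

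Choose a countable algebraically closed field $F\subset\CC$ over which $X$ and $K_X$ are defined. A point of an $F$-variety is \emph{generic} if it lies on no proper closed $F$-subvariety. Generic points are smooth, and any two are conjugate under $\operatorname{Aut}(\CC/F)$. If a subvariety contains one generic point, then its very general point is generic. We enlarge $F$ whenever auxiliary data have to be defined over it.

Let $\varepsilon$ be the Seshadri constant of $L$ at a generic point. By \cite{MM}, $X$ is covered by rational curves of $L$-degree at most $6$, so $0<\varepsilon\le6$. Put
$$k=\lceil 7/\varepsilon\rceil,\qquad H=kL,\qquad
\lambda(C,x)=\frac{H\cdot C}{\mult_xC}.$$
At a generic point $x$, every curve has $\lambda(C,x)\ge7$ and some curve has $\lambda(C,x)<13$. Curves are always irreducible.

\begin{Lemma}\label{sep}
Let $x_1,\dots,x_p$ be distinct smooth points of $X$ such that $H\cdot C\ge3\sum\mult_{x_i}C$ for every curve $C$. Then sections of $\OO_X(H)$ take arbitrary values at these points.
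\end{Lemma}
\begin{Proof}
Let $\sigma:X'\to X$ be the blow-up of the points, with exceptional divisor $E$. The divisor $(\sigma^*H-E)-K_{X'}=\sigma^*L+(\sigma^*H-3E)$ is nef and big. Hence $H^1(X',\sigma^*H-E)=0$.
\end{Proof}

The lemma applies to any two generic points. So $|H|$ is birational on $X$, and on every subvariety that contains a generic point. \emph{It remains to bound $H^3$ in terms of $m$.}

\begin{Lemma}\label{len}
For every $w\in X$ and $t\ge1$, the length of $\OO_X(H)/\mm_w^t\OO_X(H)$ is at most $m\binom{t+2}3$.
\end{Lemma}
\begin{Proof}
The module $\OO_X(H)_w$ has rank one and is Cohen--Macaulay \cite[Corollary 5.25]{KM}. So its length modulo a minimal reduction $\mathfrak q$ of $\mm_w$ is $\mult_wX$. Now filter by the powers of $\mathfrak q$, which has three generators.
\end{Proof}

Let $S\subset X$ be a surface and $G$ a prime divisor over $S$. The \emph{width} $T(G)$ is the supremum of $\ord_G(D|_S)$ over effective $D\sim_\Q H$ whose support does not contain $S$. The next lemma is a variant of \cite[Lemma 2.2]{Bo1}.

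\begin{Lemma}\label{fix}
Suppose that $S$ contains a generic point and that the centre of $G$ on $X$ is a point $w$ defined over $F$. Then $H^3\le mT(G)^3$.
\end{Lemma}
\begin{Proof}
Otherwise, for large divisible $l$, a dimension count gives a nonzero section of $\OO_X(lH)$ that lies in $\mm_w^t\OO_X(lH)$ with $t>lT(G)$. All conjugates of $(S,G)$ have the same centre and width. So the section vanishes on every conjugate of $S$, and these are dense in $X$.
\end{Proof}

The last lemma is the differentiation lemma of Nadel \cite{Na} and Ein--K\"uchle--Lazarsfeld \cite{EKL}. We include a proof of the form that we need.

\begin{Lemma}\label{dif}
Let $V\subset X$ be a subvariety defined over $F$, and let $D\sim_\Q H|_V$ be effective. If $C\subset V$ is a curve through a generic point $y$ of $V$, then
$$\mult_CD\ge\mult_yD-\lambda(C,y).$$
\end{Lemma}
\begin{Proof}
Write $lD=\operatorname{div}s$, where $s$ is a section of $\OO_V(lH)$, and put $j=\mult_Cs$. Derivations of $\CC$ over $F$ act on such sections. By the Leibniz rule, each lowers the multiplicity at any point by at most one.

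Choose $y'\in C$, generic in $V$, with $\mult_{y'}s=j$. Take \'etale coordinates $u_i$ near $y'$ defined over $F$. The numbers $u_i(y')$ are algebraically independent over $F$, so there are derivations dual to them. These act on leading forms at $y'$ as $-\partial/\partial u_i$. Hence some derivative $s'$ of $s$ of order $j$ does not vanish at $y'$. Intersecting $\operatorname{div}s'$ with $C$ gives $lH\cdot C\ge(\mult_ys-j)\mult_yC$.
\end{Proof}

\section{Short curves and the division into cases}

By a \emph{fibration} we mean a dominant rational map $X\dashrightarrow Z$ over $F$ with irreducible general fibre. The closures of its fibres over generic points are its \emph{leaves}. Statements of the following kind go back to Nakamaye \cite{Nk} and Hwang--Keum \cite{HK}.

\begin{Proposition}\label{fib}
Let $C_1,C_2$ be curves, possibly equal, through a generic point $x$, with $\lambda(C_i,x)<\lambda$. After an enlargement of $F$ that keeps $x$ generic, there is a fibration whose leaf $V$ through $x$ contains $C_1\cup C_2$ and satisfies
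$$H^r\cdot V\le(r\lambda)^r,\qquad r=\dim V.$$
\end{Proposition}
\begin{Proof}
The curves are defined over a finitely generated extension of $F(x)$. Adjoining a transcendence basis of this extension to $F$, we may assume that it is algebraic. The union of the conjugates of $C_1\cup C_2$ over $F(x)$ then spreads out to a flat family $\{\Gamma_y\}$ over an $F$-open subset of $X$. For generic $y$, each component $C$ of $\Gamma_y$ passes through $y$ and has $\lambda(C,y)<\lambda$.

Call an irreducible subvariety $W$ \emph{saturated} if it contains generic points and $\Gamma_y\subset W$ for all generic $y\in W$. By flatness it suffices to check this for very general $y\in W$. It follows that a component of the intersection of two saturated subvarieties is saturated, if it contains a generic point. So every generic $y$ lies on a unique smallest saturated subvariety $V_y$.

By uniqueness, $V_y$ is defined over $F(y)$, and all the $V_y$ are conjugate. If $y'\in V_y$ is generic, then $V_{y'}\subset V_y$, and equality holds by dimension. Thus $y\mapsto[V_y]$ defines a fibration onto a subvariety of the Chow variety, with leaves $V_y$.

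Put $V=V_x$ and suppose that $H^r\cdot V>(r\lambda)^r$. Let $y\in V$ be generic over the algebraic closure $F'$ of $F(x)$. There is an effective $D\sim_\Q H|_V$ with $\mult_yD>r\lambda$. Let $Z_j$ be the closure of the set of smooth points of $V$ where $D$ has multiplicity greater than $j\lambda$. Choose components $W_j$ of $Z_j$ with
$$y\in W_r\subset\dots\subset W_0\ne V.$$
Then $W_j=W_{j+1}$ for some $j$. Let $y'$ be a very general point of this variety. Lemma \ref{dif}, applied over $F'$, shows that every component of $\Gamma_{y'}$ lies in $Z_j$, hence in $W_j$. So $W_j$ is saturated, which contradicts $V_y=V$.
\end{Proof}

Apply the proposition to a single curve with $\lambda(C,x)<13$. There are three cases.

$(0)$ $\dim Z=0$. Then $H^3\le39^3$.

$(1)$ $\dim Z=1$. The curve $Z$ is rational, so the leaves form a linear pencil with $H^2\cdot S\le26^2$ for a generic member $S$.

$(2)$ $\dim Z=2$. The leaves are curves, smooth at generic points, so they have $H$-degree less than $13$.

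Case (2) will be reduced to the other two, with larger constants. For that reason we treat case (1) in the following form.

\begin{Proposition}\label{pen}
Suppose that $X$ carries a linear pencil whose generic member $S$ is a prime divisor with $H^2\cdot S\le d$. Then $H^3$ is bounded in terms of $m$ and $d$.
\end{Proposition}

\section{Case (1): the generic member of the pencil}

In this section and the next, $d$ is an integer, and $c$ denotes positive constants that depend only on $m$ and $d$. The value of $c$ may change from line to line.

Outside a finite set $\Xi$, the threefold $X$ is locally analytically the product of a disc and a quotient surface singularity. Choose a projective resolution $\pi:X_1\to X$ which over $X\setminus\Xi$ is the product of the disc and the minimal resolution. A component $\ell$ of a one-dimensional fibre over $X\setminus\Xi$ will be called a \emph{contracted curve}. Let $-b(\ell)\le-2$ be its self-intersection on the minimal resolution.

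A rational surface singularity with fundamental cycle $\mathcal Z$ has multiplicity $2+K\cdot\mathcal Z$. Hence in each such fibre
\begin{equation}\label{sumb}
\sum_\ell\bigl(b(\ell)-2\bigr)\le m-2 .
\end{equation}
If $E$ is a prime exceptional divisor lying over a curve, its contracted curves are numerically equivalent to each other, and $E\cdot\ell\ge-m$ for each of them.

Let $S_1$ and $S_1^*$ be the strict transforms on $X_1$ of $S$ and of a second generic member. Put $\tau=H^3/(4d)$. If $P,Q$ are nef divisors on a threefold and $P^3>3P^2Q$, then $P-Q$ is big \cite[Theorem 2.2.15]{La}. Applying this on a resolution of the pencil gives
\begin{equation}\label{R}
\pi^*H\sim_\Q\tau S_1+R,\qquad R\ge0 .
\end{equation}
We take the pencil, $\Xi$, $\pi$ and $R$ to be defined over $F$, so $S_1\not\subset\operatorname{Supp}R$.

Let $\Sigma\subset X_1$ be the union of
\begin{itemize}
\item $\pi^{-1}(\Xi)$;
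\item the base locus of the pencil on $X_1$;
\item the exceptional divisors whose contracted curves have $S_1\cdot\ell>0$.
\end{itemize}

\begin{Proposition}\label{wide}
If $G$ is a divisor over $S$ whose centre on $X_1$ lies in $\Sigma$, then
$$T(G)\ge\min\{\tau/m,\ (H^3/m)^{1/3}\}.$$
\end{Proposition}
\begin{Proof}
If the centre lies over $\Xi$, use Lemma \ref{fix}. Otherwise consider $D=\tau S_1^*+R$, which is the pull-back of an effective divisor $\Q$-linearly equivalent to $H$. If the centre lies in the base locus, then $\ord_G(D|_{S_1})\ge\tau$. Suppose that it lies in a divisor $E$ of the third kind. For a general contracted curve $\ell\subset E$ we have $0=D\cdot\ell\ge\tau-m\ord_ED$. So $\ord_G(D|_{S_1})\ge\ord_ED\ge\tau/m$.
\end{Proof}

Put $S^\circ=S_1\setminus\Sigma$. By Bertini's theorem, $S^\circ$ is smooth and transversal to all strata of the exceptional locus. A contracted curve $\ell$ through a point of $S^\circ$ has $S_1\cdot\ell=0$. It therefore lies in $S_1$ and misses $S_1^*$. In particular, $S_1$ is smooth along the whole of $\ell$, and $\ell^2=-b(\ell)$ on $S_1$.

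Let $\widetilde S\to S_1$ be a resolution that is an isomorphism over the smooth locus. We keep the letters $H$ and $L$ for their pull-backs. The system $|H|$ induces a movable linear system $M$ on $\widetilde S$. Since $M$ is nef and $H-M$ is effective, $M^2\le H^2\le d$. Each blow-up of a base point lowers $M^2$, so at most $d$ point blow-ups $Y\to\widetilde S$ make $M$ free. Call their exceptional curves \emph{extra}. An extra curve $G$ has $G^2\ge-d$ and $M\cdot G\le d$.

Let $Y^\circ\subset Y$ be the preimage of $S^\circ$, and write $K_{X_1}+B_1=\pi^*K_X$. As $S_1^*$ misses $S^\circ$, adjunction gives a $\Q$-divisor $B$ on $Y$ such that
\begin{equation}\label{CY}
K_Y+B+L\equiv0
\end{equation}
and $(Y^\circ,B)$ is the crepant pull-back of $(S^\circ,B_1|_{S^\circ})$. We know nothing about $B$ outside $Y^\circ$.

For a curve $G\subset Y$ put $a(G)=1-\ord_GB$. Call $G$ \emph{admissible} if it meets $Y^\circ$. Admissible curves are of three kinds.
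\begin{itemize}
\item Strict transforms of contracted curves, which we also call contracted. Here $G^2\ge-m-d$, and $a(G)\in(0,1]$ is the log discrepancy of the curve over the corresponding surface singularity.
\item Extra curves. Here $0<a(G)\le2^d$.
\item All other curves. Here $a(G)=1$.
\end{itemize}

The system $M$ maps $Y$ birationally onto a surface of degree at most $d$. Let $Y_0$ be the minimal resolution of the normalization of that surface, and let $\psi:Y\to Y_0$ be the induced morphism. The pairs $(Y_0,M)$ form a bounded family. So there is a very ample $N$ on $Y_0$ such that $N\cdot M$ and $|N\cdot K_{Y_0}|$ are bounded, and $cM-N$ is linearly equivalent to an effective divisor. Degrees on $Y_0$ are taken with respect to $N$. For every curve $\Gamma\subset Y_0$ we obtain
\begin{equation}\label{deg}
\deg\Gamma\le c(1+M\cdot\Gamma),\qquad
0\le\deg\psi_*L\le\deg\psi_*H\le c .
\end{equation}

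The \emph{depth} of a divisor $G$ over $Y_0$ is the number of successive blow-ups of its centre needed to extract it. Curves on $Y_0$ have depth zero.

\begin{Proposition}\label{dep}
Let $\Lambda\ge0$. If $H^3$ is large enough in terms of $m,d,\Lambda$, then the centre on $Y$ of every divisor of depth at most $\Lambda$ meets $Y^\circ$.
\end{Proposition}
\begin{Proof}
Let $D\sim_\Q H$ be effective on $Y$. It is nef, so $D\le\psi^*\psi_*D$. By (\ref{deg}), $\psi_*D$ has multiplicity at most $c$ at every point. Each blown-up point lies on at most two exceptional curves, so by induction $\ord_GD\le c\,2^j$ for $G$ of depth $j$. Thus $T(G)\le c\,2^j$, and Proposition \ref{wide} applies.
\end{Proof}

\section{Three lemmas and the end of case (1)}

Assume the conclusion of Proposition \ref{dep} for a number $\Lambda\ge0$ to be chosen later. \emph{The constants below do not depend on $\Lambda$.} Our aim is to show that $Y$ has no curves of large depth.

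Factor $\psi$ into blow-ups of points $p$. Let $G_p$ and $E_p$ be the strict and total transforms on $Y$ of the exceptional curve of $p$. The first lemma uses sums of squares of multiplicities, in the spirit of \cite{Al,AM}.

\begin{Lemma}\label{sq}
There are numbers $\delta_p\ge0$ with $\sum\delta_p^2\le c$ such that
\begin{equation}\label{rec}
a(G_p)\ge a(G)+a(G')-\delta_p .
\end{equation}
Here $G,G'$ are the earlier exceptional curves through $p$, and a missing curve is counted with $a=1$. In particular, the sum of $\delta_p$ over any $s$ of the points is at most $\sqrt{cs}$.
\end{Lemma}
\begin{Proof}
Write $\psi_*B=B^+-B^-$ with $B^\pm$ effective and without common components. These components have depth zero, so they are admissible. Those of $B^-$ are extra, and (\ref{deg}) gives $\deg B^-\le c$. Then (\ref{CY}) gives $\deg B^+\le c$.

The components of $B^+$ are contracted or extra, and their coefficients $\beta_i$ are less than $1$. So the strict transform $\widetilde B^+$ on $Y$ satisfies $(\widetilde B^+)^2\ge-(m+d)\sum\beta_i^2\ge-c$. Let $\nu_p$ be the multiplicity at $p$ of the strict transform of $B^+$. By the Hodge index theorem,
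$$\sum\nu_p^2=(B^+)^2-(\widetilde B^+)^2\le c .$$
Write $L=\psi^*\psi_*L-\sum\mu_pE_p$. Since $L$ is nef, $\mu_p\ge0$ and $\sum\mu_p^2\le(\psi_*L)^2\le c$.

Let $B'$ be the push-forward of $B$ to the surface containing $p$. By (\ref{CY}), $a(G_p)=2-\mult_pB'-\mu_p$. Also $\mult_pB'\le(1-a(G))+(1-a(G'))+\nu_p$. So we can take $\delta_p=\nu_p+\mu_p$.
\end{Proof}

\begin{Lemma}\label{run}
Let $G_1,\dots,G_s$ be a chain of contracted curves on $Y$ of depth at most $\Lambda$. If they are $\psi$-exceptional and $G_j^2=-2$ for all $j$, then $s\le c$.
\end{Lemma}
\begin{Proof}
Exactly one point is blown up on each $G_j$. Of two exceptional curves that meet, the later comes from a point on the earlier. So no curve of the chain has two later neighbours in the chain. Nor can it have two earlier ones: these would have met each other, and the earlier of them would carry two blown-up points. After reversing the chain if necessary, we therefore have $G_{j+1}=G_{p_j}$ with $p_j\in G_j$.

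Suppose that $j>1$ and that $p_j$ lies on a second exceptional curve $G'$. Then $G'$ is earlier than $G_j$, so it passes through $p_{j-1}$. It carries two blown-up points, so it differs from $G_{j-1}$. Hence there is at most one such curve $G'$ for the whole chain. Its depth is less than $\Lambda$, so it is admissible. If $a(G')<1$, then $G'^2\ge-m-d$, and $G'$ contains at most $m+d$ of the points $p_j$.

By (\ref{rec}), $a(G_{j+1})\ge a(G_j)+1-\delta_{p_j}$ for all but at most $m+d$ values of $j$. For the remaining values the inequality holds without the term $1$. Summing, we get
$$1\ge(s-1-m-d)-\sqrt{cs},$$
which bounds $s$.
\end{Proof}

\begin{Lemma}\label{disc}
There are $\eta\in(0,1)$ and $c_1$, depending only on $m$ and $d$, such that $a(G)\ge\eta$ for every curve $G\subset Y$ of depth at most $\Lambda-c_1$.
\end{Lemma}
\begin{Proof}
\emph{Step 1.} Let $G$ be an extra curve, or an admissible contracted curve with $a(G)<1/2$. We claim that the depth of any curve on $Y$ meeting $G$ exceeds that of $G$ by at most $c$.

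First, at most $c$ of the points $p$ lie on $G$. If $G$ is $\psi$-exceptional, this follows from $G^2\ge-m-d$. Otherwise $\psi(G)$ has bounded degree, by (\ref{deg}) or by the bound on $\deg B^+$, and so $\psi(G)^2-G^2\le c$. Now a curve of greater depth that meets $G$ is of the form $G_p$ with $p\in G$. All centres in its sequence of blow-ups, from the stage at which $G$ is present, lie on $G$. This proves the claim.

\emph{Step 2.} Consider the resolution graph of a quotient surface singularity satisfying (\ref{sumb}). If $v_i$ is the valence of the $i$-th vertex, the log discrepancies satisfy
$$b_ia_i=\sum_{j\text{ adjacent to }i}a_j+2-v_i .$$
By the classification of these graphs \cite[Chapter 4]{KM}, all but finitely many of them are chains, or chains with two additional $(-2)$-vertices attached at one end. These additional vertices have $a>1/2$. The equations show that adjacent vertices of the chain satisfy $a_j\le ma_i$, and that a free end of the chain has $a\ge1/m$.

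Consequently, for each $q$ there is $\eta=\eta(m,q)>0$ with the following property. Any vertex $\ell_0$ with $a(\ell_0)<\eta$ begins a path $\ell_0,\dots,\ell_q$ of distinct vertices with all $a(\ell_i)<1/2$.

\emph{Step 3.} Let $\ell_0$ be a contracted curve on $Y$ with $a(\ell_0)<\eta$, and let $\ell_0,\dots,\ell_q$ be such a path in its fibre of $\pi$. Suppose that $\ell_0$ has depth at most $\Lambda-cq$. We show by induction that each $\ell_i$ gives an admissible curve on $Y$, and that the depth grows by at most $c$ at each step.

Assume this for $\ell_i$, and let $E$ be the exceptional divisor containing $\ell_{i+1}$. At the point $\ell_i\cap\ell_{i+1}$, the branch of $E$ containing $\ell_{i+1}$ is transversal to $\ell_i$. So it cuts out on $S_1$ a smooth branch of a curve $\Gamma$. On $Y$, the curves $\ell_i$ and $\Gamma$ meet or are joined by at most $d$ extra curves. By Step 1, the depth of $\Gamma$ exceeds that of $\ell_i$ by at most $c$. Hence $\Gamma$ is admissible, and $E\not\subset\Sigma$. Then $S_1\cdot\ell_{i+1}=0$, so $\ell_{i+1}\subset S_1$ and $\Gamma=\ell_{i+1}$. This completes the induction.

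At most $c$ of the $\ell_i$ have depth zero, because their coefficients in $B^+$ exceed $1/2$. At most $m$ have $b(\ell_i)>2$, and at most $2d$ contain a centre of $Y\to\widetilde S$. The remaining ones include a chain of length at least $q/c-1$ to which Lemma \ref{run} applies. We fix $q$ so large, in terms of $m$ and $d$, that this is impossible. The lemma follows for contracted curves.

\emph{Step 4.} Let $G$ be an admissible extra curve, lying over $y\in S^\circ$. The divisor $B_1|_{S^\circ}$ has normal crossings. So $a(G)$ is at least the minimum of $1$ and the numbers $a(\ell)$, where $\ell$ runs over the contracted curves through $y$. These are joined to $G$ by extra curves, so their depth exceeds that of $G$ by at most $c$. It remains to increase $c_1$.
\end{Proof}

\noindent{\bf Proof of Proposition \ref{pen}.}
Suppose that $Y$ contains a curve of depth $s$ with $1\le s\le\Lambda-c_1$. The exceptional curves $G_1,\dots,G_s$ of its sequence of blow-ups all appear on $Y$. By (\ref{rec}) and Lemma \ref{disc},
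$$2^d\ge a(G_s)\ge\eta(s-1)-\sqrt{cs}.$$
So $s<c_2$, for a positive integer $c_2$ depending only on $m$ and $d$.

Now put $\Lambda=c_1+c_2$. We may assume that $H^3$ is large enough for Proposition \ref{dep}. Then $Y$ has no curve of depth $c_2$, and hence none of greater depth. The blow-up of any point of $Y$ therefore gives a divisor of depth at most $c_2$. By Proposition \ref{dep}, $Y=Y^\circ$. In other words, $S_1\cap\Sigma=\emptyset$.

It follows that $S_1$ is smooth and disjoint from $S_1^*$. It also contains every contracted curve that it meets, so $S_1=\pi^{-1}(S)$. By adjunction and Lemma \ref{disc}, the normalization of $S$ is an $\eta$-log canonical del Pezzo surface with anticanonical class $L$ and minimal resolution $S_1$.

Such surfaces form a bounded family \cite{Al}. Thus $L^2\cdot S\ge1/c$, and $k^2L^2\cdot S\le d$ gives $k\le c$. Boundedness also gives $t_0=t_0(m,d)\in(0,1)$ such that $(S_1,B_1|_{S_1}+tD)$ is klt for all effective $D\equiv L|_{S_1}$ and $0\le t\le t_0$.

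By (\ref{R}), there is an effective $\Theta\sim_\Q(2k/\tau)L$ on $X$ with
$$\pi^*\Theta=S_1+S_1^*+\tfrac2\tau R .$$
Suppose that $2k/\tau\le t_0$. Since $R|_{S_1}\equiv kL|_{S_1}$, inversion of adjunction shows that $(X_1,B_1+\pi^*\Theta)$ is plt near $S_1$. So $S$ is a connected component of the non-klt locus of $(X,\Theta)$. This locus also contains $\pi(S_1^*)$, contrary to the connectedness principle. Hence $H^3=4d\tau<8dk/t_0\le c$.\hfill$\Box$

\section{Case (2)}

Here $Z$ is a surface and the leaves are curves of $H$-degree less than $13$. Let $X'$ be the normalization of the graph of the fibration, with projections $\sigma:X'\to X$ and $g:X'\to Z$. Put $\mathcal E=\operatorname{Exc}(\sigma)\cup\sigma^{-1}(\operatorname{Sing}X)$. We distinguish two possibilities.

$(A)$ $\mathcal E$ dominates $Z$.

$(B)$ $\mathcal E$ does not dominate $Z$.

\begin{Proposition}\label{A} {\bf (Case (A))}
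Put $p=455m+1$. Then either $H^3\le(9p)^3$, or $X$ carries a pencil as in Proposition \ref{pen} with $H^2\cdot S\le(6p)^2$.
\end{Proposition}
\begin{Proof}
A component $E$ of $\mathcal E$ that dominates $Z$ is a surface with $\dim\sigma(E)\le1$. Through a generic point of $E$ there passes a curve that $\sigma$ maps to a point $w$. Its image in $Z$ is a curve containing a generic point of $Z$. So infinitely many leaves pass through $w$. Choose $p$ of them, $C_1,\dots,C_p$, and generic points $x_i\in C_i$.

A global section of $\mm_w^{13}\OO_X(H)$ vanishes on every $C_i$, because $H\cdot C_i<13$. By Lemma \ref{len}, evaluation of the sections of $\OO_X(H)$ at $x_1,\dots,x_p$ has rank at most $m\binom{15}3=p-1$. By Lemma \ref{sep} there is then a curve $C'$ with
$$H\cdot C'<3\sum\mult_{x_i}C'.$$
Thus $\lambda(C',x_i)<3p$ for some $i$. Moreover $C'\ne C_i$, since $C_i$ contains only one of the chosen points and $\lambda(C_i,x_i)\ge7$. Apply Proposition \ref{fib} to $C_i$ and $C'$ with $\lambda=3p$. The new leaves have dimension at least two, and the assertion follows.
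\end{Proof}

In case (B) there is a smooth open subset $X^\circ\subset X$ on which the fibration is a smooth proper morphism onto an open subset of $Z$. Its fibres are rational curves with trivial normal bundle and $L$-degree $2$. In particular $k\le6$. The use of the connectedness principle here, and at the end of Section 5, is modelled on \cite{Ji1,JZ}.

\begin{Proposition}\label{B} {\bf (Case (B))}
Either $L^3\le2\cdot48^3$, or $X$ carries a pencil as in Proposition \ref{pen} with $L^2\cdot S\le2\cdot32^2$.
\end{Proposition}
\begin{Proof}
Suppose that $L^3>2\cdot48^3$. Take generic points $x_1,x_2$ on different fibres $C_1,C_2$. There is an effective $\Theta\sim_\Q\frac1{16}L$ with multiplicity at least $3$ at both points, so $(X,\Theta)$ is not klt there.

Let $C$ be any fibre and $y\in C$. The normal bundle of $C$ is trivial, so the leading term of $\Theta$ along $C$ gives
$$\mult_y\Theta\le\mult_C\Theta+\Theta\cdot C=\mult_C\Theta+\tfrac18 .$$
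Therefore the non-klt locus in $X^\circ$ lies in the union of the fibres with $\mult_C\Theta\ge1/2$. By the connectedness principle, $C_1$ is not isolated among these fibres. So $\Theta$ has a component $S_0\supset C_1$ that is swept out by fibres and has coefficient at least $1/2$. Thus
$$L\sim_\Q8S_0+R,\qquad R\ge0 .$$

The surface $S_0$ contains a generic point, so it has a conjugate different from itself. This conjugate is also swept out by fibres. It is linearly equivalent to $S_0$, since a resolution of $X$ has irregularity zero. The two prime divisors span a pencil whose general member is prime and swept out by fibres. Enlarge $F$ so that this pencil and $R$ are defined over it, and let $S$ be a generic member.

Suppose that $L^2\cdot S>2\cdot32^2$. Choose new generic points $x_1,x_2\in S$ on different fibres $C_1,C_2$. Then $S$ is smooth along $C_i$, and $C_i\not\subset\operatorname{Supp}R$. For large divisible $l$, some nonzero section of $lL|_S$ has multiplicity greater than $32l$ at both points. By Serre's theorems it extends to $X$, and by Bertini's theorem the divisor $lD$ of a general extension is smooth on $X^\circ\setminus S$. Put
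$$\Theta'=S+\tfrac18R+\tfrac1{16}D\sim_\Q\tfrac3{16}L .$$
By adjunction, $(X,\Theta')$ is not log canonical at $x_1$ or $x_2$. So $(X,t\Theta')$ is not klt at these points for some rational $t<1$.

Let $C\ne C_1$ be a fibre near $C_1$. Then $C\not\subset\operatorname{Supp}R$. If $C\not\subset S$, then $\Theta'$ has multiplicity at most $\frac14+\frac1{16}$ at each point of $C$. If $C\subset S$, then $C\not\subset\operatorname{Supp}D$, so $(\frac18R+\frac1{16}D)|_S$ has multiplicity at most $\frac38$ at each point of $C$. By inversion of adjunction, $(X,\Theta')$ is then plt along $C$.

In both cases $(X,t\Theta')$ is klt along $C$. So $C_1$ contains a connected component of the non-klt locus, and this component does not contain $x_2$. This contradicts the connectedness principle.
\end{Proof}

Propositions \ref{A}, \ref{B} and \ref{pen} bound $H^3$ in case (2). So $H^3\le C(m)$ in all cases. We saw in Section 2 that $|H|=|-kK_X|$ is birational, and its image has degree at most $H^3$. This proves the Main Theorem.

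\end{document}
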